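\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lt}[1]{\langle #1\rangle}

\begin{document}

\title[Levi factors and stable ergodicity]{Compact Levi factors for groups of diffeomorphisms and stable ergodicity of isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stable ergodicity, Levi factor, Nash--Moser method, groups of diffeomorphisms, simultaneous linearization}
\subjclass{37C85, 37A25, 58C15, 58D05}

\begin{abstract}
We determine which finite families of isometries of a closed Riemannian manifold are stably ergodic: they are those for which the semisimple part of the compact group that they generate is transitive. Earlier results concerned spheres. The proof rests on an analogue of the smooth Levi decomposition of Monnier and Zung. If a group of diffeomorphisms approximates a compact semisimple group well enough, then its closure contains a conjugate of that group. As a second application, we extend the simultaneous linearization theorems of Dolgopyat--Krikorian and DeWitt to all irreducible symmetric spaces of compact type.
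\end{abstract}

\maketitle

\section{Introduction}

When finitely many isometries of a closed manifold act ergodically, it is natural to ask whether nearby volume-preserving diffeomorphisms do so too. The usual mechanisms for such stability are hyperbolic, and isometries have no hyperbolicity at all. For rotations of the circle the answer is negative. In this paper we answer the question in general. We do so by finding a compact semisimple group of symmetries in the closure of every perturbed group.

Recall that a tuple $(f_1,\dots,f_m)$ of diffeomorphisms of a closed manifold $M$ is \emph{ergodic} if every measurable set invariant under all the $f_i$ has zero or full Lebesgue measure. It is \emph{minimal} if the group that it generates has only dense orbits. A volume-preserving tuple is \emph{stably ergodic} if, for some $k$, all smooth volume-preserving tuples in some $C^k$-neighborhood of it are ergodic.

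In \cite{DK}, Dolgopyat and Krikorian considered rotations which generate a dense subgroup of $SO(n+1)$, $n\ge2$. They proved that a small perturbation either is smoothly conjugate to a tuple of rotations or has a uniformly negative Lyapunov exponent. They deduced stable ergodicity on $S^n$ for $n$ even. DeWitt \cite{De} extended their dichotomy to the compact symmetric spaces of rank one. To our knowledge, the parity condition in the ergodicity theorem was removed only recently, by DeWitt, Dolgopyat and Zhang \cite{DDZ}. Stably ergodic actions of a different kind, which rely on expansion, were constructed by Fakhari, Nassiri and Rajabzadeh \cite{FNR}. As far as we know, the question for isometries has remained open in general, even for left translations of $SU(2)$.

Throughout the paper, $n=\dim M\geq 1$ and
\begin{equation}\label{eq:sl}
s=[n/2]+2,\qquad l=150\,s .
\end{equation}

\begin{thm}\label{thm:ergodic}
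Let $g_1,\dots,g_m$ be isometries of a closed connected Riemannian manifold $M$. Denote by $A$ the closure of the group that they generate, by $A_0$ its identity component, and put $G=[A_0,A_0]$. Then $(g_1,\dots,g_m)$ is stably ergodic if and only if $G$ is transitive on $M$. More precisely:
\begin{itemize}
\item[(a)] If $G$ is transitive, then every tuple of $C^l$-diffeomorphisms which is sufficiently $C^l$-close to $(g_1,\dots,g_m)$, volume-preserving or not, is ergodic and minimal, and has at most one invariant probability measure.
\item[(b)] If $G$ is not transitive, then $(g_1,\dots,g_m)$ is a $C^\infty$-limit of non-ergodic tuples of isometries.
\end{itemize}
\end{thm}

For example, part (a) applies to any tuple generating a dense subgroup of a compact connected semisimple Lie group, acting on any of its homogeneous spaces. No arithmetic condition is required.

We deduce Theorem \ref{thm:ergodic} from the following result, in which the action need not be transitive. An element of $G$ and the diffeomorphism that it defines are denoted by the same letter.

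\begin{thm}\label{thm:Levi}
Let a compact connected semisimple Lie group $G$ act smoothly on a closed manifold $M$. There is a neighborhood $U$ of the identity in $\Diff^l(M)$ with the following property. Let $l\le r\le\infty$, and let $\Gamma$ be a subgroup of $\Diff^r(M)$ which meets $Ug$ for every $g\in G$. Put $q=[r/7]$, with $q=\infty$ if $r=\infty$. Then there is $\Psi\in\Diff^q(M)$ such that
$$\Psi\, G\,\Psi^{-1}\subset\overline\Gamma ,$$
where the closure is taken in $\Diff^q(M)$. By shrinking $U$, one can make $\Psi$ arbitrarily $C^1$-close to the identity.
\end{thm}

By analogy with \cite{MZ}, we call $\Psi G\Psi^{-1}$ a \emph{compact Levi factor} of $\overline\Gamma$. Nothing is assumed about the algebraic structure of $\Gamma$, which in our applications is typically a free group. Semisimplicity cannot be dropped, since a torus is approximated by its finite subgroups.

Theorem \ref{thm:Levi} also yields a linearization theorem. A probability measure $\nu$ is \emph{stationary} if $\nu=\frac1m\sum_i f_{i*}\nu$. For an ergodic stationary measure, we denote by $\lambda_-(\nu)$ the smallest Lyapunov exponent of the composition of independent, uniformly chosen $f_i$.

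\begin{thm}\label{thm:linear}
Let $M=G/H$, where $G$ is a compact connected semisimple Lie group and the identity component of $H$ acts irreducibly on the tangent space at the base point. Give $M$ a $G$-invariant metric, and let $g_1,\dots,g_m$ generate a dense subgroup of $G$. If $f_1,\dots,f_m$ are $C^\infty$-diffeomorphisms sufficiently $C^l$-close to $g_1,\dots,g_m$, then one of the following holds:
\begin{itemize}
\item[(i)] there is $\Psi\in\Diff^\infty(M)$ such that all the $\Psi^{-1}f_i\Psi$ are isometries;
\item[(ii)] there is $c>0$ such that $\lambda_-(\nu)\le -c$ for every ergodic stationary measure $\nu$.
\end{itemize}
\end{thm}

This covers the irreducible symmetric spaces of compact type of any rank. The dichotomy fails for products, as we show at the end of the paper.

Our method comes from the work of Monnier and Zung \cite{MZ}, which builds on that of Conn \cite{Co}. They turn an approximate copy of a compact semisimple Lie algebra, inside a Poisson algebra, into an exact copy. Their tools are a version of Whitehead's lemma with Sobolev estimates and a Nash--Moser iteration, in which a low norm decays rapidly while the high norms grow at a controlled rate. We follow the same plan inside $\Gamma$. The difficulty is that neither averaging nor smoothing preserves $\Gamma$: we can only multiply and invert. We therefore prove a Whitehead lemma \emph{with integer coefficients}, in which the homotopy operator is replaced by a word. The length of this word plays the role of the smoothing parameter.

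Several other ingredients have a history. The correction of almost homomorphisms by averaging is due to Grove, Karcher and Ruh \cite{GKR}; see also Kazhdan \cite{Ka}. The replacement of an average by a random sample is Maurey's empirical method \cite{Pi}. Commutators are used to refine approximations in the Solovay--Kitaev algorithm \cite{Ki}. The idea of studying a group of diffeomorphisms through the small elements and the flows in its closure appears, in the analytic category, in the work of Ghys \cite{Gh} and Loray--Rebelo \cite{LR}. We have not tried to optimize $l$, and our method says nothing about $C^1$- or $C^2$-small perturbations.

The paper is organized as follows. Sections \ref{sec:homotopy} and \ref{sec:ineq} contain the Whitehead lemma and the estimates for compositions. In Section \ref{sec:proof} we describe the iteration and prove Theorem \ref{thm:Levi}, assuming two technical lemmas which are established in Section \ref{sec:technical}. Theorems \ref{thm:ergodic} and \ref{thm:linear} are proved in Sections \ref{sec:transitive} and \ref{sec:exponents}.

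\section{Homotopy operators with integer coefficients}\label{sec:homotopy}

In Sections \ref{sec:homotopy}--\ref{sec:technical}, $G$ and $M$ are as in Theorem \ref{thm:Levi}. The letters $C$ and $C_k$ denote constants which may change from line to line. They depend only on the action and, in the second case, on $k$. We fix a bi-invariant metric on $G$, and integrate with respect to the Haar probability measure.

By the equivariant embedding theorem \cite{Mo}, we may assume that $M$ is an invariant submanifold of an orthogonal representation $\R^N$ of $G$. We give $M$ the induced metric. The group $G$ acts linearly on $V^k=C^k(M,\R^N)$ by
$$(a\cdot v)(x)=a\,v(a^{-1}x).$$
This action preserves the norm $\|v\|_k=\max_{j\le k}\sup_M|\nabla^jv|$, as well as the Sobolev norm $\|v\|_{H^k}$ defined by the same covariant derivatives. Since $s-1>n/2$, we have
\begin{equation}\label{eq:sobolev}
\|v\|_0\le C\|v\|_{H^{s-1}},\qquad \|v\|_{H^{s-1}}\le C\|v\|_{s-1}.
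\end{equation}
An element $X$ of the Lie algebra of $G$ acts as a first order operator, so $\|X\cdot v\|_k\le C_k|X|\,\|v\|_{k+1}$. We denote by $Pv=\int_G a\cdot v\,da$ the projection onto the invariant vectors.

Let $F$ be the free group with one generator $\lt g$ for each $g\in G$, and let $\pi:F\to G$ be the homomorphism defined by $\pi\lt g=g$. Any map $v:G\to V^s$ extends uniquely to a map $\hat v:F\to V^s$ such that
\begin{equation}\label{eq:crossed}
\hat v(\lt g)=v(g),\qquad \hat v(ww')=\hat v(w)+\pi(w)\cdot\hat v(w').
\end{equation}
In particular $\hat v(w^{-1})=-\pi(w)^{-1}\cdot\hat v(w)$. The map $\hat v$ is additive on $\ker\pi$, and
\begin{equation}\label{eq:conj}
\hat v(w\rho w^{-1})=\pi(w)\cdot\hat v(\rho)\qquad(\rho\in\ker\pi,\ w\in F).
\end{equation}

The usual homotopy formula expresses a 1-cochain $v$ as a coboundary plus an average of values of its differential. The next lemma says that this average can be cancelled, almost entirely, by replacing each generator with a word.

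\begin{lem}\label{lem:Whitehead}
Let $v:G\to V^s$ be a bounded Borel map. Put $\|v\|_s=\sup_g\|v(g)\|_s$ and $u=\int_G v(h)\,dh$. For every integer $K\ge1$ and every $g\in G$, there is a word $w_g\in F$ of length at most $44K$ such that $\pi(w_g)=g$ and
\begin{equation}\label{eq:Whitehead}
\|\hat v(w_g)-(u-g\cdot u)\|_0\le CK^{-1/2}\|v\|_s .
\end{equation}
\end{lem}

\begin{proof}
We first obtain \eqref{eq:Whitehead} modulo invariant vectors. Fix $g$, and for $h\in G$ put
$$\rho_h=\lt g\lt h\lt{gh}^{-1}\in\ker\pi,\qquad c_h=\hat v(\rho_h)=v(g)+g\cdot v(h)-v(gh).$$
Then $\|c_h\|_s\le3\|v\|_s$, and by the invariance of the Haar measure,
\begin{equation}\label{eq:homotopy}
\bar c:=\int_G c_h\,dh=v(g)-(u-g\cdot u).
\end{equation}

Since $G$ is compact and connected, there is a bounded Borel map $a\mapsto X_a$ from $G$ to its Lie algebra with $\exp X_a=a$. For $c\in V^s$ we have
$$a\cdot c-c=\int_0^1\exp(tX_a)\cdot(X_a\cdot c)\,dt .$$
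Hence $P\bar c-\bar c$ is the expectation of the random vector
$$Y=\exp(tX_a)\cdot(X_a\cdot c_h),$$
where $(h,a,t)$ is uniformly distributed in $G\times G\times[0,1]$. We have $\|Y\|_{H^{s-1}}\le C\|v\|_s$. If $Y_1,\dots,Y_K$ are independent copies of $Y$, then, because $H^{s-1}$ is a Hilbert space,
$$\mathbb E\,\Big\|\frac1K\sum_{j=1}^KY_j-(P\bar c-\bar c)\Big\|_{H^{s-1}}^2\le\frac{C\|v\|_s^2}{K}.$$
By \eqref{eq:sobolev}, we can therefore choose points $(h_j,a_j,t_j)$, $1\le j\le K$, for which the corresponding values $Y_j$ satisfy
\begin{equation}\label{eq:sample}
\Big\|\frac1K\sum_jY_j-(P\bar c-\bar c)\Big\|_0\le CK^{-1/2}\|v\|_s .
\end{equation}

Next we remove the denominator $K$. Put $b_j=\exp(t_jX_{a_j})$ and $b_j'=\exp((t_j+1/K)X_{a_j})$. As $s\ge2$, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
\Big\|b_j'\cdot c_{h_j}-b_j\cdot c_{h_j}-\frac1KY_j\Big\|_0\le CK^{-2}\|v\|_s .
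\end{equation}
Consider the word
$$z_g=\prod_{j=1}^K\big(\lt{b_j'}\rho_{h_j}\lt{b_j'}^{-1}\big)\big(\lt{b_j}\rho_{h_j}^{-1}\lt{b_j}^{-1}\big)\in\ker\pi .$$
Its length is at most $10K$, and by \eqref{eq:conj} we have $\hat v(z_g)=\sum_j(b_j'\cdot c_{h_j}-b_j\cdot c_{h_j})$. The word $y_g=z_g\lt g$ has length at most $11K$, and $\pi(y_g)=g$. From \eqref{eq:homotopy}, \eqref{eq:sample} and \eqref{eq:Taylor} we get
\begin{equation}\label{eq:modinv}
\hat v(y_g)-(u-g\cdot u)=p_g+e_g,\qquad\|e_g\|_0\le CK^{-1/2}\|v\|_s,
\end{equation}
where $p_g=P\bar c$ is invariant under $G$.

It remains to eliminate $p_g$, and it is here that semisimplicity is used. By Got\^o's theorem \cite{Go}, every element of a compact connected semisimple Lie group is a commutator. Write $g=aba^{-1}b^{-1}$, and put $w_g=y_ay_by_a^{-1}y_b^{-1}$. The map $\beta(w)=\hat v(w)-(u-\pi(w)\cdot u)$ satisfies the product rule in \eqref{eq:crossed}. Therefore
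$$\beta(w_g)=(1-aba^{-1})\cdot\beta(y_a)+(a-g)\cdot\beta(y_b).$$
The operators $1-aba^{-1}$ and $a-g$ annihilate invariant vectors and have norm at most $2$. So \eqref{eq:Whitehead} follows from \eqref{eq:modinv}, applied to $a$ and to $b$.
\end{proof}

\section{Some useful inequalities}\label{sec:ineq}

For a $C^k$-map $f:M\to M$, we write $\Delta f=f-\id\in V^k$ and $|f|_k=\|\Delta f\|_k$. For $a\in G$ we have
\begin{equation}\label{eq:equivariant}
\Delta(afa^{-1})=a\cdot\Delta f,\qquad |afa^{-1}|_k=|f|_k .
\end{equation}
Denote by $\pr$ the nearest point projection from a tubular neighborhood of $M$ onto $M$.

We will use the standard tame estimates; see \cite[Appendix A]{Ho} and \cite[Part II]{Ha}. There is $c_0>0$ such that $f$ is a diffeomorphism whenever $|f|_1\le c_0$, and such that, for all $k\ge1$,
\begin{align}
\|v\|_j&\le C_k\|v\|_0^{1-j/k}\|v\|_k^{j/k}&&\text{if }0\le j\le k,\label{eq:interp}\\
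\|v\circ f\|_k&\le C_k\big(\|v\|_k+\|v\|_1|f|_k\big)&&\text{if }|f|_1\le1,\label{eq:comp}\\
|f^{-1}|_k&\le C_k|f|_k&&\text{if }|f|_1\le c_0,\label{eq:inv}\\
|\pr\circ(\id+u)|_k&\le C_k\|u\|_k&&\text{if }\|u\|_1\le c_0.\label{eq:proj}
\end{align}
The mean value theorem also gives
\begin{equation}\label{eq:mvt}
\|v\circ f-v\|_0\le C\|v\|_1|f|_0 .
\end{equation}

We will compose a large number of maps, so we need constants which do not depend on that number.

\begin{lem}\label{lem:long}
There is $c_1>0$ with the following property. Let $f_1,\dots,f_L\in\Diff^r(M)$, put $S_k=\sum_i|f_i|_k$, and assume that $S_1\le c_1$. Then $f=f_1\circ\dots\circ f_L$ satisfies
$$|f|_k\le C_kS_k\quad(1\le k\le r,\ k<\infty),\qquad \Big\|\Delta f-\sum_i\Delta f_i\Big\|_0\le CS_1^2 .$$
\end{lem}

\begin{proof}
Put $h_i=f_i\circ\dots\circ f_L$ and $h_{L+1}=\id$. Then $\Delta h_i=\Delta h_{i+1}+\Delta f_i\circ h_{i+1}$. As long as $|h_{i+1}|_1\le1$, Inequality \eqref{eq:comp} gives
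\begin{equation}\label{eq:gronwall}
|h_i|_k\le(1+C_k|f_i|_1)\,|h_{i+1}|_k+C_k|f_i|_k .
\end{equation}
Take first $k=1$. If $2C_1c_1\le1$, then descending induction on $i$ shows that $|h_i|_1\le2C_1\sum_{j\ge i}|f_j|_1\le1$ for all $i$. So \eqref{eq:gronwall} holds for all $i$ and $k$, and it yields $|f|_k\le C_ke^{C_kc_1}S_k$. Finally,
$$\Delta f-\sum_i\Delta f_i=\sum_i(\Delta f_i\circ h_{i+1}-\Delta f_i),$$
and by \eqref{eq:mvt} the $i$-th term has norm at most $C|f_i|_1S_1$.
\end{proof}

Applying the lemma to $f\circ f^{-1}$ and using \eqref{eq:inv}, we get, for $|f|_1$ small,
\begin{equation}\label{eq:inv2}
\|\Delta(f^{-1})+\Delta f\|_0\le C|f|_1^2 .
\end{equation}

\section{Proof of Theorem \ref{thm:Levi}}\label{sec:proof}

We measure the error of an arbitrary map $\varphi:G\to\Diff^r(M)$ by
$$E_k(\varphi)=\sup_{g\in G}|\varphi(g)g^{-1}|_k .$$
Here and below, $k$ denotes a finite integer with $k\le r$, and we only consider maps $\varphi$ for which all the $E_k(\varphi)$ are finite. The first technical lemma describes one step of the algorithm.

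\begin{lem}\label{lem:step}
There is $c_2>0$ with the following property. Let $\Gamma\subset\Diff^r(M)$ be a subgroup, $r\ge s$, let $\varphi:G\to\Gamma$ be a map, and let $K\ge1$ be an integer with $KE_1(\varphi)\le c_2$. Then there exist $\psi\in\Diff^r(M)$ and a map $\varphi':G\to\psi^{-1}\Gamma\psi$ such that, for all $k\ge1$,
\begin{align}
|\psi|_k&\le C_kE_k(\varphi),\label{eq:step1}\\
E_k(\varphi')&\le C_kKE_k(\varphi),\label{eq:step2}\\
E_0(\varphi')&\le C\big(K^{-1/2}E_s(\varphi)+K^2E_s(\varphi)^2\big).\label{eq:step3}
\end{align}
\end{lem}

Inequality \eqref{eq:step3} improves the error at the cost of $s$ derivatives. Inequality \eqref{eq:step2} loses no derivatives, and the power of $K$ in it does not depend on $k$. These two facts allow us to do without smoothing operators.

Let $t_0>1$ be a large number, and put
$$t_{d+1}=t_d^{11/10},\qquad K_d=\lceil t_d^{2/5}\rceil\le 2t_d^{2/5}.$$
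We start from $\Gamma_0=\Gamma$ and a map $\varphi_0:G\to\Gamma_0$. Given $\varphi_d:G\to\Gamma_d$, we apply Lemma \ref{lem:step} with $K=K_d$. We obtain a diffeomorphism $\psi_d$, the group $\Gamma_{d+1}=\psi_d^{-1}\Gamma_d\psi_d$, and a map $\varphi_{d+1}:G\to\Gamma_{d+1}$.

\begin{lem}\label{lem:induction}
Assume that $r\ge l$, that $t_0$ is larger than a constant depending only on the action, and that $E_l(\varphi_0)\le t_0^{-1}$. Then the above construction can be carried out for all $d\geq 0$, and we have
\begin{itemize}
\item[$(1_d)$] $E_0(\varphi_d)\le t_d^{-1}$,
\item[$(2_d)$] $E_l(\varphi_d)\le t_d^{5}$,
\item[$(3_d)$] $E_s(\varphi_d)\le Ct_d^{-24/25}$.
\end{itemize}
Moreover, for each $k\geq1$ there is $B_k<\infty$, which may depend on $\varphi_0$, such that $E_k(\varphi_d)\le B_kt_d^5$ for all $d$.
\end{lem}

Both lemmas are proved in the next section. We now show how they imply the theorem.

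\begin{proof}[Proof of Theorem \ref{thm:Levi}]
Take $t_0$ large, and put $U=\{f:|f|_l<t_0^{-1}\}$. For each $\gamma\in\Gamma$, the set of $g\in G$ with $\gamma g^{-1}\in U$ is open. By hypothesis these sets cover $G$. So there is a map $\varphi_0:G\to\Gamma$ with finitely many values such that $E_l(\varphi_0)\le t_0^{-1}$. All the $E_k(\varphi_0)$ are finite, and Lemma \ref{lem:induction} applies.

Put $\Psi_d=\psi_0\circ\dots\circ\psi_{d-1}$, so that $\Gamma_d=\Psi_d^{-1}\Gamma\Psi_d$. By \eqref{eq:step1} and $(3_d)$,
\begin{equation}\label{eq:C1sum}
\sum_d|\psi_d|_1\le C\sum_dt_d^{-24/25},
\end{equation}
and the right hand side tends to $0$ as $t_0\to\infty$. In particular we may assume that it is less than $c_1$.

Let $j\ge1$ be an integer with $6j<r$, and choose $k$ with $6j<k\le r$. Interpolating between $(1_d)$ and the last assertion of Lemma \ref{lem:induction}, we get
\begin{equation}\label{eq:decay}
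E_j(\varphi_d)\le C_kB_k^{j/k}\,t_d^{-1+6j/k}.
\end{equation}
The exponent is negative, so $\sum_d|\psi_d|_j<\infty$. By Lemma \ref{lem:long}, the sequence $(\Psi_d)$ is bounded in $C^j$. It converges in $C^0$, since $\|\Psi_d\circ\psi_d-\Psi_d\|_0\le C|\psi_d|_0$ by \eqref{eq:mvt}. By \eqref{eq:interp} it converges in $C^{j-1}$.

If $r=\infty$, this holds for every $j$. If $r$ is finite, we can take $j=q+1$, because $6(q+1)\le 6r/7+6<r$. In both cases $\Psi_d$ converges in $C^q$ to a map $\Psi$. By \eqref{eq:C1sum} and Lemma \ref{lem:long}, $|\Psi|_1$ is as small as we wish when $t_0$ is large. Hence $\Psi$ is a $C^q$-diffeomorphism.

Finally, \eqref{eq:decay} shows that $\varphi_d(g)\to g$ in $C^q$ for every $g\in G$. Since $\Diff^q(M)$ is a topological group, the elements $\Psi_d\,\varphi_d(g)\,\Psi_d^{-1}$ of $\Gamma$ converge to $\Psi g\Psi^{-1}$.
\end{proof}

\section{Proof of the technical lemmas}\label{sec:technical}

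\begin{proof}[Proof of Lemma \ref{lem:step}]
Write $E_k=E_k(\varphi)$. If $E_0=0$, take $\psi=\id$ and $\varphi'=\varphi$. Assume now that $E_0>0$. We take $c_2$ small enough for all the applications of Section \ref{sec:ineq} made below.

\smallskip
$\bullet$ \emph{Reduction to a Borel map.} Divide $G$ into finitely many Borel cells of diameter at most $E_0$. Choose a point $g_j$ in each cell, and replace $\varphi$ on that cell by the constant $\varphi(g_j)$. For $g$ in the cell we have
$$\varphi(g_j)g^{-1}=\big(\varphi(g_j)g_j^{-1}\big)\circ\big(g_jg^{-1}\big),\qquad|g_jg^{-1}|_k\le C_kE_0 .$$
By Lemma \ref{lem:long}, this replacement multiplies each $E_k$, $k\ge1$, by at most a constant $C_k$. So we may assume that
$$v(g)=\Delta\big(\varphi(g)g^{-1}\big)$$
defines a Borel map from $G$ to each $V^k$. It is bounded by $E_k$. Put $u=\int_Gv(h)\,dh$, so that $\|u\|_k\le E_k$.

\smallskip
$\bullet$ \emph{Evaluation of words.} Denote again by $\varphi$ the homomorphism $F\to\Gamma$ which sends $\lt g$ to $\varphi(g)$. Put $R(w)=\varphi(w)\pi(w)^{-1}$. Then
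$$R(ww')=R(w)\circ\big(\pi(w)R(w')\pi(w)^{-1}\big),\qquad R(\lt g^{-1})=g^{-1}R(\lt g)^{-1}g .$$
Thus, if $w$ has length $L\le44K$, then $R(w)$ is a composition of $L$ maps, each of which is conjugate under $G$ to some $R(\lt g)^{\pm1}$. Compare these formulas with \eqref{eq:crossed}. By \eqref{eq:equivariant} and \eqref{eq:inv2}, the sum of the displacements $\Delta$ of these $L$ maps differs from $\hat v(w)$ by at most $CLE_1^2$ in $C^0$. Lemma \ref{lem:long} and \eqref{eq:inv} now give
\begin{equation}\label{eq:words}
|R(w)|_k\le C_kKE_k,\qquad\|\Delta R(w)-\hat v(w)\|_0\le CK^2E_1^2 .
\end{equation}

\smallskip
$\bullet$ \emph{The change of coordinates.} Put $\psi=\pr\circ(\id+u)$. Inequality \eqref{eq:step1} follows from \eqref{eq:proj}. In particular, $\psi$ is a diffeomorphism. We claim that
\begin{equation}\label{eq:psi}
\|\Delta\psi-u\|_0\le CE_0^2 .
\end{equation}
Indeed, for $x\in M$ and small $\xi\in\R^N$, we have $\pr(x+\xi)=x+T_x\xi+O(|\xi|^2)$, where $T_x$ is the derivative of $\pr$ at $x$. For $\xi=v(h)(x)$, the point $x+\xi$ lies in $M$, so $\xi=T_x\xi+O(E_0^2)$. Integrating over $h$, we get $u(x)=T_xu(x)+O(E_0^2)$. Applying the expansion to $\xi=u(x)$ gives \eqref{eq:psi}.

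\smallskip
$\bullet$ \emph{The new error.} Let $w_g$ be the words given by Lemma \ref{lem:Whitehead}, and put
$$\varphi'(g)=\psi^{-1}\varphi(w_g)\psi\in\psi^{-1}\Gamma\psi .$$
Since $\pi(w_g)=g$, we have
$$\varphi'(g)g^{-1}=\psi^{-1}\circ R(w_g)\circ(g\psi g^{-1}).$$
Apply Lemma \ref{lem:long} to these three factors. Together with \eqref{eq:inv}, \eqref{eq:step1} and \eqref{eq:words}, it gives \eqref{eq:step2}. Together with \eqref{eq:inv2}, \eqref{eq:words} and \eqref{eq:psi}, it gives
$$\big\|\Delta\big(\varphi'(g)g^{-1}\big)-\big(-u+\hat v(w_g)+g\cdot u\big)\big\|_0\le CK^2E_1^2 .$$
Inequality \eqref{eq:step3} now follows from \eqref{eq:Whitehead}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:induction}]
Inequalities $(1_0)$ and $(2_0)$ hold by hypothesis. Assume that $\varphi_d$ has been constructed and satisfies $(1_d)$ and $(2_d)$. The conditions imposed on $t_0$ below do not depend on $d$.

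\smallskip
$\bullet$ Proof of $(3_d)$. Since $s/l=1/150$, the interpolation inequality \eqref{eq:interp} gives
$$E_s(\varphi_d)\le Ct_d^{-149/150}\,t_d^{5/150}=Ct_d^{-24/25}.$$
In particular $K_dE_1(\varphi_d)\le Ct_d^{-14/25}\le c_2$ if $t_0$ is large. So Lemma \ref{lem:step} applies, and $\varphi_{d+1}$ is defined.

\smallskip
$\bullet$ Proof of $(1_{d+1})$. By \eqref{eq:step3} and $(3_d)$,
$$E_0(\varphi_{d+1})\le C\big(t_d^{-1/5-24/25}+t_d^{4/5-48/25}\big)\le Ct_d^{-28/25}.$$
As $28/25>11/10$, this is at most $t_{d+1}^{-1}$ if $t_0$ is large.

\smallskip
$\bullet$ Proof of $(2_{d+1})$ and of the last assertion. We have $t_{d+1}^5=t_d^{5+1/2}$. So \eqref{eq:step2} gives, for every $k\ge 1$,
$$\frac{E_k(\varphi_{d+1})}{t_{d+1}^5}\le C_k\,t_d^{-1/10}\,\frac{E_k(\varphi_d)}{t_d^5}.$$
For $k=l$, the factor $C_lt_d^{-1/10}$ is at most $1$ if $t_0$ is large. This proves $(2_{d+1})$. For any other $k$, the factor is at most $1$ for all but finitely many $d$. Hence $E_k(\varphi_d)/t_d^5$ is bounded.
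\end{proof}

\section{The case of transitive actions}\label{sec:transitive}

We first check that the hypothesis of Theorem \ref{thm:Levi} is stable under perturbation of generators. The unperturbed maps need not be isometries.

\begin{lem}\label{lem:open}
Let $G$, $M$ and $U$ be as in Theorem \ref{thm:Levi}. Suppose that the closure in $\Diff^l(M)$ of the group generated by $\mathbf g=(g_1,\dots,g_m)$ contains $G$. If $\mathbf f=(f_1,\dots,f_m)$ is sufficiently $C^l$-close to $\mathbf g$, then the group generated by $\mathbf f$ meets $Ug$ for every $g\in G$.
\end{lem}

\begin{proof}
Choose an open neighborhood $U'$ of the identity with $U'U'\subset U$. Since $G$ is compact, there are finitely many words $W_j$ in $m$ letters such that, for each $g\in G$, we have $W_j(\mathbf g)g^{-1}\in U'$ for some $j$. If $\mathbf f$ is close to $\mathbf g$, then $W_j(\mathbf f)W_j(\mathbf g)^{-1}\in U'$ for all $j$.
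\end{proof}

\begin{prop}\label{prop:transitive}
Let $\Gamma$ be as in Theorem \ref{thm:Levi}, and assume that $G$ is transitive on $M$. Then:
\begin{itemize}
\item[(a)] every orbit of $\Gamma$ is dense;
\item[(b)] $\Gamma$ has at most one invariant probability measure, and such a measure has a positive density of class $C^{q-1}$;
\item[(c)] every $\Gamma$-invariant measurable set has zero or full Lebesgue measure;
\item[(d)] every $\Gamma$-invariant measurable tensor field agrees almost everywhere with a field of class $C^{q-1}$.
\end{itemize}
\end{prop}

\begin{proof}
After conjugating by $\Psi$, we may assume that each $g\in G$ is the $C^1$-limit of a sequence $\gamma_d\in\Gamma$. A closed set or a probability measure which is invariant under all the $\gamma_d$ is invariant under $g$. The only nonempty closed $G$-invariant set is $M$, and the only $G$-invariant probability measure is the normalized Riemannian volume. This proves (a) and (b).

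Let $T$ be a measurable tensor field. By Lusin's theorem, it agrees with a continuous field outside a set of arbitrarily small measure. The Jacobians of the maps $\gamma_d^{\pm1}$ are uniformly bounded, so $\gamma_d^*T\to g^*T$ in measure. Thus, if $T$ is $\Gamma$-invariant, then $g^*T=T$ almost everywhere, for every $g\in G$.

Fix $x_0\in M$. The measurable function $a\mapsto(a^*T)(x_0)$ on $G$ is almost everywhere invariant under each left translation. By Fubini's theorem, it is almost everywhere equal to a constant $T_0$. This function is equivariant under right translation by the stabilizer of $x_0$, so the stabilizer fixes $T_0$. Therefore $T$ agrees almost everywhere with the smooth $G$-invariant field whose value at $x_0$ is $T_0$. This proves (d). Taking for $T$ the indicator function of an invariant set, we obtain (c).
\end{proof}

In particular, if $r=\infty$ and $\Gamma$ preserves a measurable Riemannian metric, then it preserves a smooth one.

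\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
The group $A$ is a compact Lie group acting smoothly on $M$, and $G$ is a closed connected semisimple normal subgroup of $A$. Part (a) follows from Lemma \ref{lem:open} and Proposition \ref{prop:transitive}.

For part (b), put $Q=A/G$. Its identity component is a torus $T$, and $Q/T$ is finite, of order $p$ say. Denote by $T[j]$ the $j$-torsion subgroup of $T$. The class in $H^2(Q/T,T)$ of the extension $Q$ is killed by $p$, so it comes from $H^2(Q/T,T[p])$. In other words, there is a finite subgroup $Q_1\subset Q$ with $Q=TQ_1$.

The subgroups $T[j]Q_1$ are finite, and they become dense in $Q$ as $j\to\infty$. Their preimages $A^j\subset A$ are closed subgroups with identity component $G$, and they become dense in $A$. So $(g_1,\dots,g_m)$ is a limit of tuples with entries in $A^j$.

Since $M$ is connected and $G$ is not transitive, all orbits of $G$ have dimension less than $n$. The same is then true for $A^j$. The distance to an orbit of $A^j$ is a nonconstant continuous $A^j$-invariant function. Hence no tuple with entries in $A^j$ is ergodic.
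\end{proof}

\section{The case of vanishing Lyapunov exponents}\label{sec:exponents}

We will use the entropy inequality which underlies the invariance principle. It goes back to Ledrappier \cite{Le}, and was proved for diffeomorphisms by Crauel \cite{Cr} and Avila--Viana \cite{AV}. Let $F_1,\dots,F_m$ be smooth diffeomorphisms of a closed manifold of dimension $D$, and let $\mu$ be a stationary measure. Suppose that the smallest Lyapunov exponent is at least $-\chi$ almost everywhere, where $\chi\geq0$. Then
$$\frac1m\sum_i\int\log\frac{dF_{i*}\mu}{d\mu}\,dF_{i*}\mu\le D\chi .$$
By Pinsker's inequality, this implies the following bound in the total variation norm:
\begin{equation}\label{eq:entropy}
\sum_i\|F_{i*}\mu-\mu\|^2\le2mD\chi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\Gamma$ be the group generated by the $f_i$. By Lemma \ref{lem:open} and Theorem \ref{thm:Levi}, after a smooth conjugation we may assume that $G\subset\overline\Gamma$ in $\Diff^\infty(M)$. Suppose that (ii) fails. Then there are ergodic stationary measures $\nu_j$ with $\liminf\lambda_-(\nu_j)\ge0$. We will show that the $f_i$ are isometries.

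By \eqref{eq:entropy}, any weak limit of the $\nu_j$ is $\Gamma$-invariant. It is then $G$-invariant, so it is the normalized volume. Thus the $f_i$ preserve the volume, and the exponents of each $\nu_j$ have sum zero. Consequently, all the exponents of $\nu_j$ tend to $0$ as $j\to\infty$.

Let $\hat\nu_j$ be a stationary measure on the projective bundle $\mathbb P(TM)$ which projects to $\nu_j$. The derivative of the induced action on $\mathbb P(TM)$ is block triangular. One diagonal block is the derivative $B$ of the action on $M$. The other is the derivative of the projectivization of $B$; its norm, and the norm of its inverse, are at most $\|B\|\,\|B^{-1}\|$. The exponents of a block triangular cocycle are those of its diagonal blocks. So the exponents of $\hat\nu_j$ tend uniformly to $0$ as well. By \eqref{eq:entropy} again, a weak limit $\hat\nu$ of the $\hat\nu_j$ is $\Gamma$-invariant, and therefore $G$-invariant.

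Denote by $x_0$ the base point of $M=G/H$. Being $G$-invariant, $\hat\nu$ disintegrates over the volume into measures $\eta_{gx_0}=g_*\eta$, where $\eta$ is an $H$-invariant probability measure on $\mathbb P(T_{x_0}M)$. The measure $\eta_x$ depends continuously on $x$. By uniqueness of the disintegration, $Df_i(x)_*\eta_x=\eta_{f_i(x)}$ for almost every $x$, and hence for every $x$.

The measure $\eta$ gives no mass to proper projective subspaces. Indeed, otherwise consider the subspaces of positive mass which have the least possible dimension. Any two of them meet in a null set, so only finitely many have maximal mass. These are permuted by $H$, and so fixed by its identity component. This contradicts irreducibility.

Let $S$ be the group of linear maps of $T_{x_0}M$ with determinant $\pm1$ which preserve $\eta$. Furstenberg's lemma \cite[Lemma 3.2.1]{Zi} states that a probability measure on projective space with noncompact stabilizer is carried by the union of two proper subspaces. So $S$ is compact, and it preserves an inner product. As $S$ contains the isotropy action of $H$, which is irreducible, this inner product is a multiple of the Riemannian one.

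Finally, given $i$ and $x$, choose $a,b\in G$ with $ax_0=x$ and $bf_i(x)=x_0$. The derivative of $bf_ia$ at $x_0$ belongs to $S$. Hence $Df_i(x)$ is an isometry, and (i) holds.
\end{proof}

\emph{Remark.} Theorem \ref{thm:linear} fails for a product $M_1\times M_2$ of homogeneous spaces of positive dimension of compact connected semisimple groups $G_1$ and $G_2$. Write $g_1=(a_1,b_1)\in G_1\times G_2$. Choose $a\in G_1$ of finite order close to $a_1$, and a small nonconstant smooth $a$-invariant function $\theta$ on $M_1$. Choose $Z$ in the Lie algebra of a maximal torus containing $b_1$, acting nontrivially on $M_2$. Put
$$f_1(x,y)=\big(ax,\ b_1\exp(\theta(x)Z)\,y\big),\qquad f_i=g_i\quad(i\ge2).$$
The derivatives of the $f_i$ are block triangular with isometric diagonal blocks, so all Lyapunov exponents vanish. On the other hand, the iterates
$$f_1^j(x,y)=\big(a^jx,\ b_1^j\exp(j\theta(x)Z)\,y\big)$$
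have unbounded derivatives. So $f_1$ is not smoothly conjugate to an isometry. The tuple is nevertheless ergodic, by Theorem \ref{thm:ergodic}.

\end{document}
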